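# Constant-Round Feistel Networks Have Optimal Quantum Query Security

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article determines, up to a constant factor, how many quantum queries are needed to distinguish a Feistel network with a large fixed number of rounds from a random permutation. Suppose that the round functions are independent uniformly random functions on a set of size $N=2^n$. We prove that there are absolute constants $c>0$ and $r_0$ such that, for large $N$, every adversary making $cN$ adaptive superposition queries to the $r_0$-round network and its inverse has advantage at most $1/N$. This order is optimal, since $O(N)$ classical queries suffice for an attack. The best earlier bound we know for a fixed number of rounds is of order $N^{1/4}$. The proof reduces adaptive queries to parallel ones through a doubly robust property of cascades, and then bounds the Hoeffding expansion of a parallel test degree by degree.

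*Keywords:* Double Robustness; Feistel Network; Hoeffding Decomposition; Limited Independence; Quantum Query Complexity.

## 1 Introduction

Feistel networks are a basic tool in cryptography. They underlie block ciphers such as DES and give the standard construction of pseudorandom permutations from pseudorandom functions (Luby and Rackoff, 1988). In this paper, we study the balanced network with ideal round functions. Let $Z=\{0,1\}^n$, $N=2^n$, $\Omega=Z^2$ and $M=N^2$. Put $\sigma(a,b)=(b,a)$ and $S_f(a,b)=(a,b\oplus f(a))$. The $r$-round network is
$$\Psi_r=S_{f_r}\sigma\cdots S_{f_1}\sigma,$$
where $f_1,\dots,f_r:Z\to Z$ are independent and uniform. A quantum query to a permutation $P$ of $\Omega$ is the unitary $|\pm,x,y\rangle\mapsto|\pm,x,y\oplus P^{\pm1}(x)\rangle$. For random $P$, let $\mathrm{Adv}_q(P)$ be the largest difference, over all $q$-query algorithms, between the acceptance probabilities under $P$ and under a uniform permutation. For fixed $r$, counting shows that security cannot extend beyond $O(N)$ queries. The problem is whether some fixed number of rounds attains this limit against quantum queries.

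### 1.1 Related literature

For classical queries, Luby and Rackoff (1988) proved that four rounds are secure when $q\ll N^{1/2}$. Maurer and Pietrzak (2003) and Hoang and Rogaway (2010) reached $N^{1-\delta}$ queries with a number of rounds that grows as $\delta\to0$. The approach of Patarin (2004), developed further by Cogliati et al. (2023), gives $N/\mathrm{poly}(n)$ queries for six rounds. These arguments analyze query transcripts, which a quantum algorithm does not have.

The quantum question goes back to Zhandry (2012). Three rounds are broken by forward queries (Kuwakado and Morii, 2010), and four by two-sided queries (Ito et al., 2019). Bhaumik et al. (2024) found a gap in the four-round forward security proof of Hosoyamada and Iwata (2019) and recovered it for non-adaptive queries. Carolan (2025) gave the first two-sided result, for seven rounds and order $N^{1/6}$ queries. Most recently, Bhaumik (2026) proved $\mathrm{Adv}_q(\Psi_5)\le104q^2/\sqrt N$. This settles the minimal number of rounds but leaves the query complexity open. For a different construction, the sum of random permutations, Fourier methods give quantum security far beyond the birthday bound (Choi et al., 2026; Bhaumik et al., 2026).

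We borrow several ideas. The product inequality (1) is the quantum form of a principle of Vaudenay (2003). Lemma 1 is an analogue of the composition theorem of Maurer and Pietrzak (2004), and its proof uses the minimax argument of Kretschmann et al. (2008). Obtaining independence from expansion and peeling follows Siegel (2004). Correcting approximate independence to exact independence follows Alon and Lovett (2013). The purification in Lemma 5 is in the spirit of Zhandry (2019), and the three-register estimate in Appendix G adapts an argument of Tomamichel et al. (2013).

### 1.2 Our contributions

We prove that distinguishing $\Psi_r$ from a uniform permutation has quantum query complexity $\Theta(N)$ for every sufficiently large fixed $r$ (Theorem 3). The number of rounds is an absolute constant, and the query bound loses neither a power of $N$ nor a logarithm. Thus superposition queries save at most a constant factor over the classical counting attack. The constant $r_0$ is extremely large, and we make no claim about five or six rounds.

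The main obstacle is that every constant-round network has sets of $o(N)$ inputs that use very few entries of the round functions. These sets cannot be excluded by conditioning. We show instead that a suitably prepared parallel test gives them little weight, and that the remaining configurations contract quickly.

### 1.3 Organization and notations

Section 2 reduces the problem to parallel queries and develops two preliminary properties of the network. Section 3 analyzes parallel tests and states the main theorem. Section 4 concludes. All proofs are in the Appendix.

Throughout, $N$ is sufficiently large, $[j]=\{1,\dots,j\}$, and $C$ denotes constants that do not depend on $N$ and may change between occurrences. The *row* of $(a,b)\in\Omega$ is $a$. Maps act on tuples coordinatewise. The symbols $\|\cdot\|$, $\|\cdot\|_{HS}$ and $\|\cdot\|_\diamond$ denote the Hilbert space or operator norm, the Hilbert–Schmidt norm and the diamond norm; see Watrous (2018) for the standard quantum facts we use. A random permutation is *$d$-wise independent* if it maps each tuple of $d$ distinct points to an exactly uniform tuple of distinct points. We fix
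$$k=3200,\qquad m=10^6k^3,\qquad \delta_0=\frac1{20(m+1)},\qquad d=2\lfloor N^{1-\delta_0}/2\rfloor .$$

## 2 Feistel Security Using Parallel Queries

In this section, we introduce a measure of parallel security and show that it controls adaptive security. We then give two properties of Feistel rounds that will be used to bound it.

### 2.1 A parallel security measure

Let $\pi(g)|x\rangle=|g(x)\rangle$. For a random permutation $P$, define the channel $\Phi_P(\rho)=\mathbb E\,\pi(P)^{\otimes t}\rho\,\pi(P^{-1})^{\otimes t}$, and write $\Phi$ for this channel when $P$ is uniform. Set
$$\varepsilon_t(P)=\|\Phi_P-\Phi\|_\diamond .$$
A cascade of two independent permutations is doubly robust: it is uniform as soon as either factor is. Hence $\Phi_{PP'}-\Phi=(\Phi_P-\Phi)(\Phi_{P'}-\Phi)$, and
$$\varepsilon_t(PP')\le\varepsilon_t(P)\,\varepsilon_t(P').\tag{1}$$
For the same reason, composing with an independent permutation never increases $\varepsilon_t$.

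### 2.2 A doubly robust reduction for adaptive queries

Double robustness can also be used during an attack. If one factor is uniform, then the purified state of an adaptive algorithm depends on the other factor as if that factor had been queried in parallel. Alternating the two roles gives the following lemma, proved in Appendix A.

**Lemma 1.** *If $P_1$ and $P_2$ are independent, then*
$$\mathrm{Adv}_q(P_2P_1)\le(16q+2)\big\{\varepsilon_{4q}(P_1)^{1/2}+\varepsilon_{4q}(P_2^{-1})^{1/2}\big\}.$$

By (1) and Lemma 1, it suffices to find a constant-round network whose parallel error is a negative power of $N$ when $t$ is of order $N$.

### 2.3 Peeling and exact independence

Consider a composition $Q$ of independent random permutations in which $s$ pairs of consecutive Feistel rounds, with uniform round functions, are marked. The *cell* of an input in a round is the entry of the round function that it reads. Within a set of inputs, a cell is *private* if exactly one input reads it, and *shared* if several do. A set is *peelable* if every nonempty subset has a marked pair in which at least half of its members have both cells private within that subset. The next three lemmas are proved in Appendices B–D.

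**Lemma 2.** *For every tuple $x$ of $b$ distinct inputs and every $y\in\Omega^b$,*
$$\Pr\{Q(x)=y,\ x\text{ is peelable}\}\le(4s^2/M)^b .$$

**Lemma 3.** *For each $\delta\in(0,1)$ there is $r(\delta)$ such that $\Psi_{r(\delta)}$ is within total variation distance $O(1/N)$ of a $\lfloor N^{1-\delta}\rfloor$-wise independent permutation.*

**Lemma 4.** *Let $Q$ consist of eight marked pairs, each preceded by a $d$-wise independent permutation, with all factors independent. Every fixed set of $t\le N/400$ inputs is peelable with probability $1-O(1/N)$.*

**Remark 1.** The proof of Lemma 3 shows that, with high probability, *all* sets of size at most $N^{1-\delta}$ are peelable. This cannot hold at size $cN$. Whatever the round functions, independent random sets of $a$ cells per round contain all the cells of $M(a/N)^r$ inputs on average. This far exceeds $ra$ once $a\gg N^{1-1/(r-1)}$.

## 3 Theoretical Properties

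In this section, we expand the expectation of a parallel test by degree. Lemma 3 handles degrees up to $d$, and Theorem 1 handles the rest.

### 3.1 Hoeffding expansion of a parallel test

Let $\psi$ be a Hilbert-space-valued function on $\Omega^t$, supported on tuples of distinct points. Call it *spread* if
$$\sum_{y:\,y_I=v}\|\psi(y)\|^2\le(256/M)^{|I|}\qquad\text{for all }I\subseteq[t],\ v\in\Omega^I .$$
Given an operator $O$ with $\|O\|\le1$, define $p(F)=\langle\psi\circ F,\,O(\psi\circ F)\rangle$ for every function $F:\Omega\to\Omega$. When $F$ is a permutation, $\psi\circ F=\pi(F^{-1})^{\otimes t}\psi$.

Take the Hoeffding (1948) decomposition of $p$ with respect to a uniformly random function $F$. Its components have degree at most $2t$. For a tuple $z$ of $j$ distinct points, let $p_z(y)$ be the component indexed by $\{z_1,\dots,z_j\}$, evaluated at $F(z)=y$. For a matrix $\mathsf K$ indexed by $\Omega^j$, set
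$$\mathcal P_j(\mathsf K)=\frac1{j!}\sum_{z\text{ distinct}}\ \sum_{y\in\Omega^j}\mathsf K(z,y)\,p_z(y).$$
In matrix expressions we identify $F$ with the matrix $1\{F(x)=y\}$, so matrix products are read from left to right. Then $p(F)=\sum_j\mathcal P_j(F^{\otimes j})$. For complex matrices indexed by $\Omega$ and by $\Omega^j$, define the norms
$$\|A\|_*^2=\frac1M\sum_x\Big(\sum_y|A(x,y)|\Big)^2,$$
$$\mathrm{cost}(\mathsf K)=\inf\Big\{\sum_\alpha\prod_{i=1}^j\|A_{\alpha i}\|_*:\ \mathsf K=\sum_\alpha\bigotimes_{i=1}^jA_{\alpha i}\Big\}.$$

**Lemma 5.** *If $\psi$ is spread and $1\le j\le2t$, then $|\mathcal P_j(\mathsf K)|\le(Ct/j)^j\,\mathrm{cost}(\mathsf K)$.*

The proof is in Appendix E.

### 3.2 Decay of the high-degree terms

Let $J$ be the matrix on $\Omega$ with all entries $1/M$. The vectors $e_{l,\xi}(a,b)=N^{-1/2}1\{a=l\}(-1)^{\xi\cdot b}$, for $l,\xi\in Z$, form an orthonormal basis; we call $\xi$ the *frequency*. For a map $\xi:Z\to Z$, let $\Pi_\xi$ project onto the span of the vectors $e_{l,\xi(l)}$. Let $K$ be the largest power of two not exceeding $N^{1/(240k^2)}$. The *color* of a point consists of the first $\log_2K$ bits of its row.

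**Assumption 1.** *The permutations $W_1,\dots,W_m$ satisfy the following.*

(a) *For all $s$ and all $\xi,\xi':Z\to Z$, we have $\|\Pi_\xi(W_s-J)\Pi_{\xi'}\|\le N^{-1/8}$.*

(b) *For all $s$, $l$ and $\Delta\ne0$, the points $W_s(l,b)$ and $W_s(l,b\oplus\Delta)$ have the same color for at most $8N/K$ values of $b$.*

(c) *Let $0\le a\le b\le m$, let the $f_s$ be arbitrary functions, and let the $T_s$ be arbitrary sets of rows. If $\omega_a$ is uniform on $\Omega$ and $\omega_s=W_s(S_{f_{s-1}}(\omega_{s-1}))$ for $s>a$, then*
$$\Pr\{\text{the row of }\omega_s\text{ is in }T_s\text{ for all }a\le s\le b\}\le\prod_{s=a}^b\frac{|T_s|}N+N^{-1/3}.$$

**Remark 2.** Part (c) holds simultaneously for all $f_s$. We can therefore condition on Assumption 1 while keeping the round functions between the $W_s$ uniform.

**Lemma 6.** *Independent $d$-wise independent permutations $W_1,\dots,W_m$ satisfy Assumption 1 with probability $1-O(1/N)$.*

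On $\Omega^j$, let $\mathsf D$ be the diagonal indicator of tuples of distinct points, let $\mathsf H=(1-J)^{\otimes j}$, and let $\mathsf E=\mathbb E_fS_f^{\otimes j}$. All three are orthogonal projections.

**Theorem 1.** *Suppose Assumption 1 holds, and let $\mathsf K=\mathsf EW_1^{\otimes j}\mathsf E\cdots W_m^{\otimes j}\mathsf E$. For $d<j\le N$,*
$$\mathrm{cost}(\mathsf D\mathsf K\mathsf H)\le(Cj/N)^j .$$

Lemma 6 and Theorem 1 are proved in Appendices F and G. When Theorem 1 is combined with Lemma 5, the powers $j^j$ cancel, and degree $j$ contributes at most $(Ct/N)^j$.

### 3.3 Security and optimality

The following two theorems are proved in Appendix H.

**Theorem 2.** *There are absolute constants $c_*>0$ and $r_*$ such that $\varepsilon_t(\Psi_{r_*})\le N^{-1/3}$ for all $t\le c_*N$.*

**Theorem 3.** *There are absolute constants $c>0$, $r_0$ and $n_0$ such that, for all $n\ge n_0$, $r\ge r_0$ and $q\le cN$,*
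$$\mathrm{Adv}_q(\Psi_r)\le N^{-\lfloor r/r_0\rfloor}.$$
*Conversely, if $r\le N/2$, then $rN$ classical queries achieve advantage at least $1-(2/N)^{rN}$.*

## 4 Conclusion

We have shown that a fixed number of Feistel rounds attains the largest possible order of security against adaptive two-sided quantum queries.

Several questions remain. It would be useful to bring $r_0$ down to a practical size and to find the smallest number of rounds with query complexity $\Theta(N)$. Another direction is to treat unbalanced networks, where the expansion argument of Appendix C would need to be replaced.

## Appendix

### A. Proof of Lemma 1

Put $t=4q$ and $G=\mathrm{Sym}(\Omega)$, with the uniform probability measure. Call a vector-valued function $\zeta$ on $G$ *parallel* if $\zeta(g)=T(\pi(g)^{\otimes t}\otimes1)\psi$ for a unit vector $\psi$ and a contraction $T$. Let $P$ have law $\mu$, and let $\iota:L^2(G)\to L^2(\mu)$ be restriction. We claim that there is a contraction $U:L^2(G)\to L^2(\mu)$ with
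$$\|(\iota-U)\zeta\|\le\varepsilon_t(P)^{1/2}\quad\text{for all parallel }\zeta.\tag{2}$$
It suffices to treat $T=1$. Then $\iota\zeta$ and $\zeta$ purify the outputs of $\Phi_P$ and $\Phi$. For each $\psi$, Uhlmann's theorem and the Fuchs–van de Graaf inequality give a contraction with $\mathrm{Re}\langle\iota\zeta,U\zeta\rangle\ge1-\varepsilon_t(P)/2$. This expression is bilinear in $U$ and the reduced state of $\psi$ on the query registers. The minimax theorem gives one $U$ for all $\psi$, and (2) follows.

Take $\iota_1,U_1$ for $P_1$. Take $\iota_2,U_2$ for $P_2^{-1}$ and transport them by $g\mapsto g^{-1}$. Let $e_1,e_2$ be the corresponding bounds in (2), and put $\Gamma=U_2\otimes U_1$. Call $\eta(g_2,g_1)$ *balanced* if it is parallel as a function of $g_1$ and as a function of $g_2^{-1}$, with the other variable viewed as an $L^2(G)$ register. For such $\eta$,
$$\|\Gamma\eta-(U_2\otimes\iota_1)\eta\|\le e_1,\qquad\|\Gamma\eta-(\iota_2\otimes U_1)\eta\|\le e_2.\tag{3}$$

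A query can be implemented with four applications of $\pi(g)^{\pm1}$: apply $\pi(g)$, copy if the direction is $+$, apply $\pi(g)^{-1}$ twice, copy if the direction is $-$, and apply $\pi(g)$. Thus every intermediate state $\xi(g)$ of the algorithm has coordinates in the span of the matrix coefficients of $\pi^{\otimes t}$. On this span, left and right translation each decompose into irreducible constituents of the self-dual representation $\pi^{\otimes t}$. Each therefore embeds isometrically in a multiple of $\pi^{\otimes t}$, so $\xi(g_2g_1)$ is balanced.

Consider a step $\xi'(g)=\pi(g)\xi(g)$. Let $O_i$ be multiplication by $\pi(g_i)$, and set
$$\eta_0=\xi(g_2g_1),\qquad\eta_1=O_1\eta_0,\qquad\eta_2=O_2\eta_1=\xi'(g_2g_1).$$
The function $\eta_1$ is also balanced: use $\eta_1=O_1\eta_0$ for its dependence on $g_2$, and $\eta_1=O_2^{-1}\eta_2$ for its dependence on $g_1$. Since $O_1$ commutes with $U_2\otimes\iota_1$ and $O_2$ commutes with $\iota_2\otimes U_1$, (3) gives
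$$\|O_2O_1\Gamma\eta_0-\Gamma\eta_2\|\le2(e_1+e_2).$$
Inverse steps obey the same bound by unitarity, and all other gates commute with $\Gamma$. The error for the constant initial state is at most $e_1+e_2$.

The real purified final state is therefore within $(2t+1)(e_1+e_2)$ of $\Gamma$ applied to the ideal one. As $\Gamma$ is a contraction on the purifying registers, the real acceptance probability exceeds the ideal one by at most twice this amount. The same holds for rejection. ∎

### B. Proof of Lemma 2

We use induction on $b$, the case $b=0$ being trivial. On the stated event, some marked pair and some $I\subseteq[b]$ with $|I|\ge b/2$ witness peelability of $x$. There are at most $s2^b$ choices.

Fix a choice, and condition on everything except the two functions of that pair. Each equation $Q(x_i)=y_i$ now prescribes their values at two known cells, found by running forward from $x_i$ and backward from $y_i$. On the event, the cells for $i\in I$ are private, so these equations have probability $M^{-|I|}$. They are independent of the event that the other equations hold and the other inputs are peelable, since that event depends only on the other cells. The probability is thus at most
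$$s2^bM^{-b}(4s^2)^{b/2}\le(4s^2/M)^b.\qquad∎$$

### C. Proof of Lemma 3

Constants here may depend on $\delta$. We prove $\lfloor N^{1-2\delta}\rfloor$-wise independence, which suffices.

Identify an input with its *path* $(x_i)$, where $x_{i+1}=x_{i-1}\oplus f_i(x_i)$. Its cell in round $i$ is $(i,x_i)$, and two consecutive cells determine the path. A *link* at round $i$ is an ordered pair of distinct paths with the same $x_{i+1}$. A list of links is *independent* if, in each round $i$, their pairs of round-$i$ cells are distinct edges of a forest.

Suppose paths are specified by $(x_{a-1},x_a)$. A prescribed list of $h$ pairs at rounds $i\ge a$ is then an independent list of links with probability at most $N^{-h}$. Indeed, expose the $f_i$ in order; each link prescribes a difference of two values of $f_i$.

*Step 1: weak expansion.* Let $L=\lceil24/\delta\rceil$, $R_\ell=2\cdot100^\ell$, $w=36\lceil3/\delta\rceil$ and $r=wR_L$, and consider $\Psi_r$. A *window* is an interval of rounds, and $V_I(z)$ is the number of cells that a set of paths $z$ uses in the window $I$. Define
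$$\kappa_\ell=\max\{|z|/V_I(z):\ |I|=R_\ell,\ 0<V_I(z)\le N^{1-\delta}\}.$$
Then $N\ge\kappa_0\ge\dots\ge\kappa_L$. We claim that $\kappa_L\le1$ with probability $1-O(1/N)$.

Suppose $\kappa_L>1$. For some $\ell$, we have $\kappa_\ell\le N^{1/L}\kappa$ with $\kappa=\kappa_{\ell+1}>1$. Choose a set $z$ and a window attaining $\kappa$. Each cell of $z$ in this window lies on at least $\lceil\kappa\rceil\ge2$ of its paths, since otherwise deleting those paths would increase the ratio.

Split the window into 100 equal windows and discard the first and last. Let $I$ be a remaining window with the fewest cells, say $v$. The remaining windows on one side of $I$ contain at least $48v$ cells. The recurrence is reversible, so we may suppose this is the later side.

Construct $h=12v$ links on that side in turn, each starting from a cell not touched by an earlier link of its round. Such lists are independent. Each step has at least $2h\lceil\kappa\rceil(\lceil\kappa\rceil-1)\ge h\kappa^2$ choices. Let $\tilde z\supseteq z$ consist of all paths whose cells in $I$ are among the $v$ chosen cells. Since $|\tilde z|\le\kappa_\ell v\le N^{1/L}\kappa h$, the number of independent lists in $\tilde z$ is at least
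$$\big(|\tilde z|^2N^{-2/L}/h\big)^h .$$

On the other hand, fix $I$ and the $v$ cells, and condition on the functions in $I$. This determines $\tilde z$, and the expected number of such lists is at most $(r|\tilde z|^2/N)^h$. By Markov's inequality and a union bound,
$$\Pr\{\kappa_L>1\}\le C\sum_{v\le N^{1-\delta}}\Big(\frac{erN}v\Big)^v\Big(\frac{12rvN^{2/L}}N\Big)^{12v}\le\sum_{v\le N^{1-\delta}}\big\{C(v/N)^{10}\big\}^v=O(1/N).$$
Outside this event, every set of $b\le N^{1-\delta}$ paths uses at least $b$ cells in each window of length $R_L$.

*Step 2: peelability.* The probability that some set of $b\le N^{1-\delta}$ paths has $h=\lceil3/\delta\rceil b$ independent links is at most
$$\sum_bM^b\binom{rb^2}hN^{-h}\le\sum_b(C/N)^b=O(1/N).$$
Exclude this event too, and fix a set of $b$ paths. For each $i<r$, form the simple bipartite graph on its cells in rounds $i$ and $i+1$, with one edge per path. Let $V_i$ count its cells in round $i$, and let $c_i$ count the components. Spanning forests give $\sum_i(V_i-c_i)\le h$, and telescoping gives $\sum_i(V_{i+1}-c_i)\le h+b$.

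Call a cell *exceptional* if it lies in a component with more than one edge. Such a component has $u\ge3$ vertices, so $u\le3(u-2)$. There are therefore at most $3(2h+b)\le9h$ exceptional cells, and one of the $w$ disjoint windows of length $R_L$ contains at most $b/4$ of them.

All shared cells are exceptional. By Step 1, at most $b/4$ paths have only shared cells in this window. A path with both kinds of cells there has an exceptional private cell, so there are at most $b/4$ such paths. At least half of the paths are thus private throughout the window. Marking all consecutive pairs of rounds, we conclude that with probability $1-O(1/N)$ every set of at most $N^{1-\delta}$ inputs is peelable.

*Step 3: agreements.* Let $Q$ be $\Psi_r$ conditioned on this event. Let $P=Q\Psi_2$, with independent factors, and let $P'$ be an independent copy of $P$. Put $T=Q^{-1}P'$, which is independent of $\Psi_2$. By Lemma 2, $\Pr\{T(x)=y\}\le(C/M)^b$ for tuples of $b\le N^{1-\delta}$ distinct points. Also, $P(x)=P'(x)$ if and only if $\Psi_2(x)=T(x)$.

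For a tuple $x$, call an index *tied* if the second coordinate of $x_i$, or the first coordinate of $T(x_i)$, recurs at another index. Given $T$, each untied index satisfies its equation with probability $1/M$, independently of the other equations.

The map sending an input to its two cells in $\Psi_2$ is a bijection. So the expected number of agreeing $b$-tuples with all indices tied is at most $C^b$ times the probability that $b$ independent uniform pairs are all tied. That probability is at most $4^b(b/N)^{b/2}$, because at least $b/2$ entries must repeat an earlier entry. Hence, for $s\le N^{1-\delta}$,
$$\sum_{x\in\Omega^s\text{ distinct}}\Pr\{P(x)=P'(x)\}\le\sum_{b=0}^s\binom sb(CN^{-\delta/2})^b=(1+CN^{-\delta/2})^s.\tag{4}$$

*Step 4: exact independence.* Let $\mu$ be the law of $P$. For a partition $\lambda$ of $M$, let $\rho_\lambda$ be the real orthogonal irreducible representation, put $\hat\mu(\lambda)=\mathbb E\rho_\lambda(P)$, and call $j=M-\lambda_1$ its *level*. By Young's rule (see Diaconis, 1988), for $s\le M/2$ the multiplicity of $\rho_\lambda$ in the action on distinct $s$-tuples is at least $\binom sj$ if $j\le s$, and is zero otherwise. In particular, the dimensions at level $j\le M/2$ sum to at most $M^j$.

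The left side of (4) is the squared Hilbert–Schmidt norm of the averaged action on distinct $s$-tuples. Taking $s=j\lfloor N^{\delta/3}\rfloor$ gives
$$\|\hat\mu(\lambda)\|_{HS}^2\le(1+CN^{-\delta/2})^s\Big/\binom sj\le N^{-\delta j/4},\qquad1\le j\le N^{1-2\delta}.$$
Let $a=\lceil32/\delta\rceil$. Summing over these levels, define
$$\phi(g)=\sum_\lambda\dim(\rho_\lambda)\,\mathrm{tr}\{\hat\mu(\lambda)^a\rho_\lambda(g)^{-1}\}.$$
This function has mean zero, and $|\phi|\le\sum_{j\ge1}M^jN^{-4j}\le1/N$. With $\upsilon$ the uniform law, the measure
$$\frac{\mu^{*a}+(1/N-\phi)\,\upsilon}{1+1/N}$$
is a probability measure within $1/N$ of $\mu^{*a}$. By Fourier inversion, its coefficients vanish at all these levels, so it is $\lfloor N^{1-2\delta}\rfloor$-wise independent. Finally, $\mu^{*a}$ is within $O(1/N)$ of the law of $\Psi_{a(r+2)}$. ∎

### D. Proof of Lemma 4

For $b\le d$ distinct inputs, the cell pairs in the eight marked pairs form independent uniform tuples of distinct points. Since $d^2=o(M)$, any $h$ prescribed cell equalities among them that form a forest in each round have probability at most $2N^{-h}$.

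Join two inputs if they share a cell. By counting trees, a component of size at least $d$ exists with probability at most
$$2\binom td d^{d-2}(16/N)^{d-1}\le2N(16et/N)^d .$$
Define the *rank* of a $b$-set as $16b$ minus its number of cells. Some subset of size $b\le d$ has rank at least $2b$ with probability at most
$$2\sum_{b\le d}\binom tb\binom{8b^2}{2b}N^{-2b}\le2\sum_{b\le d}(b/N)^b=O(1/N).$$
Rank is additive over components. So, outside these events, every nonempty $b$-subset has rank less than $2b$, and hence fewer than $4b$ incidences with shared cells. In one of the eight pairs, fewer than $b/2$ of its members have a shared cell. ∎

### E. Proof of Lemma 5

Let $u$ be the uniform law on $\Omega$. Let $a$ be a complex measure with total mass zero and $|a|(\Omega)=w$. For a function $g$, write $g_0=\int g\,du$ and $\tilde g=g-g_0$. Define two maps into $\mathbb C\oplus\mathbb C\oplus L^2(u)\oplus L^2(|a|)$ by
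$$Lg=\Big(g_0+\textstyle\int g\,d\bar a,\ \int g\,d\bar a,\ \tilde g,\ \tilde g\Big),\qquad Rg=\Big(g_0+\int g\,da,\ -\int g\,da,\ \tilde g,\ \frac{da}{d|a|}\tilde g\Big).$$
Expanding gives $\langle Lg,Rh\rangle=\int\bar gh\,d(u+a)$ and $\|L1\|=\|R1\|=1$. By Cauchy–Schwarz, $\|Lg\|^2$ and $\|Rg\|^2$ are at most $\int|g|^2d\nu$, where
$$\nu=(1+3w)u+(3+2w)|a|,\qquad\nu(\Omega)=1+6w+2w^2.$$

Let $A$ have zero row sums and $\|A\|_*\le1$. Apply the construction to each matrix row $A(\omega,\cdot)$ to obtain $L_\omega$, $R_\omega$ and $\nu_\omega$. For a tuple $x$ of distinct points, let $\psi_x$ be the function $F\mapsto\psi(F(x))$. Set $\Theta_L=\sum_x|x\rangle\otimes(\bigotimes_\omega L_\omega)\psi_x$, and define $\Theta_R$ likewise. Integrating $p$ against $\bigotimes_\omega(u+A(\omega,\cdot))$ gives
$$\sum_j\mathcal P_j(A^{\otimes j})=\langle\Theta_L,(O\otimes1)\Theta_R\rangle .$$
Write $\sum_\omega\nu_\omega(y)=1+\beta(y)$, so that $\beta\ge0$ and $\sum_y\beta(y)\le8M\|A\|_*$. Since $\psi$ is spread,
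$$\|\Theta_L\|^2\le\sum_y\|\psi(y)\|^2\prod_{i=1}^t\{1+\beta(y_i)\}\le(1+2048\|A\|_*)^t,$$
and the same holds for $\Theta_R$. Rescale $A$ so that $\|A\|_*=j/(2t)$, and apply Cauchy's coefficient estimate along $\theta A$, $|\theta|=1$. This gives $|\mathcal P_j(A^{\otimes j})|\le(Ct\|A\|_*/j)^j$.

A general $A$ can be replaced by $A(1-J)$, which leaves $\mathcal P_j(A^{\otimes j})$ unchanged and at most doubles the norm. Finally, $\mathcal P_j(A_1\otimes\dots\otimes A_j)$ is symmetric and multilinear, so polarization loses at most a factor $j^j/j!\le e^j$. ∎

### F. Proof of Lemma 6

Let $X=\sum_xh(x,W(x))$, where $h$ is real and $|h|\le1$. For uniform $W$, the martingale inequality of Maurey (1979) gives $\mathbb E|X-\mathbb EX|^d\le(CMd)^{d/2}$. As $d$ is even, this moment is unchanged under $d$-wise independence. Hence
$$\Pr\{|X-\mathbb EX|>CN^{3/2}\}\le2^{-d}.\tag{5}$$
Partition the rows into $g=\lceil N^{2\delta_0}\rceil$ groups, each of size at most $a_0=\lceil N^{1-2\delta_0}\rceil$. Note that $a_0\log N=o(d)$. Put $v=\lceil N^{0.1}\rceil$.

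*(a)* Let $B(l,l')=\langle e_{l,\xi(l)},(W-J)e_{l',\xi'(l')}\rangle$. The probability that $W$ sends $v$ points of some row into a single row is at most $N^22^v/v!$. Otherwise all entries of $B$ are at most $v/N$ in absolute value.

For sign vectors $\tau,\tau'$, each restricted to one group, $N\tau^\top B\tau'$ has the form $X-\mathbb EX$. The groups, signs and relevant frequencies can be chosen in at most $g^2(2N)^{2a_0}=2^{o(d)}$ ways. By (5), with the required probability $\|B\|_{\infty\to1}\le Cg^2N^{1/2}\le N^{0.6}$ for all $\xi,\xi'$. Then
$$\|B\|^2\le\|B^\top B\|_{\infty\to\infty}\le(v/N)\|B\|_{\infty\to1}\le N^{-1/4}.$$

*(b)* Let $Y$ count the pairs $\{b,b\oplus\Delta\}$ whose images have the same color. Any $v$ given pairs do so with probability at most $(2/K)^v$, so $\mathbb E\binom Yv\le(N/K)^v/v!$. Thus $\Pr\{Y\ge4N/K\}\le3^{-v}$. Take a union bound over $s,l,\Delta$.

*(c)* First suppose each $T_s$ lies in one group. Only the values of $f_s$ on $T_s$ matter, so there are $2^{o(d)}$ choices. Apply (5) to each $W_s$ conditionally on the earlier ones. Each step multiplies the surviving fraction of points by $|T_s|/N$, up to an additive error $CN^{-1/2}$. For general $T_s$, sum over at most $g^{m+1}=O(N^{0.1})$ choices of groups. The total error is $O(N^{-0.4})$. ∎

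### G. Proof of Theorem 1

Call a matrix on $\Omega$ *tame* if all its absolute row and column sums are at most one. Multiplying by a tame matrix on either side does not increase $\|\cdot\|_*$. Say that a matrix on $\Omega^j$ has *mass* at most $B$ if it is a linear combination of tensor products of tame matrices whose coefficients have absolute sum at most $B$. Multiplying by it increases cost by a factor of at most $B$.

For $I\subseteq[j]$, let $\mathsf H_I$ be the tensor product with factor $1-J$ on $I$ and $J$ elsewhere. Put $\Lambda=\sum_{|I|\ge j/4}\mathsf H_I$ and $\tilde\Lambda=\mathsf D\Lambda\mathsf D$. The projections $\Lambda$ and $\mathsf H$ have mass at most $C^j$, and $\mathsf E$ has mass at most one. The operators $\mathsf D$ and $\mathsf H_I$ commute with $P^{\otimes j}$ for every permutation $P$.

*Step 1: distinctness.* For $\rho\ge3$, put $\epsilon=2/(\rho-1)^2$. Let $X=0$ with probability $1-\epsilon$. Otherwise let $X=\rho e^{\mathrm i\theta}$, where $\theta$ has density
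$$\frac1{2\pi}\Big\{1+\frac2\epsilon\sum_{h\ge2}(-1)^{h-1}(h-1)\rho^{-h}\cos h\theta\Big\}\ge0 .$$
Then $\mathbb EX^h=(-1)^{h-1}(h-1)$ for $h\ge1$. So $\mathbb E(1+X)^h$ equals one for $h\le1$ and zero for $h\ge2$. If $\mathbf X$ is diagonal with independent entries of this law, then
$$\mathsf D=\mathbb E(1+\mathbf X)^{\otimes j}.\tag{6}$$
Taking $\rho=3$ shows that $\mathsf D$ has mass at most $4^j$.

Now take $\rho=\sqrt N$ and expand $\mathsf H_I\mathsf D\mathsf H$ by (6). Each factor in $I$ has $*$-norm at most $8\sqrt N$. Each other factor equals $J\mathbf X(1-J)$ and has $*$-norm at most $2\rho\hat\epsilon$, where $\hat\epsilon$ is the fraction of nonzero diagonal entries of $\mathbf X$. For $h\le N$ we have $\mathbb E\hat\epsilon^h\le(\epsilon+h/M)^h\le(4/N)^h$. Summing over $|I|<j/4$ gives
$$\mathrm{cost}\{(1-\Lambda)\mathsf D\mathsf H\}\le16^jN^{-j/4}.$$
Since $\mathsf D=\tilde\Lambda^m+\sum_{s=0}^{m-1}\tilde\Lambda^s\mathsf D(1-\Lambda)\mathsf D$, the matrix $\mathsf D\mathsf K\mathsf H$ differs by cost at most $C^jN^{-j/4}\le(Cj/N)^j$ from
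$$\mathsf E(W_1^{\otimes j}\tilde\Lambda)\mathsf E\cdots(W_m^{\otimes j}\tilde\Lambda)\mathsf E\,\mathsf H.\tag{7}$$

For a tuple $x$, call a row *heavy* if it contains more than $k$ indices, and call an index *light* if its row is not heavy. Let $\mathsf C$ be the diagonal indicator that at least $j/100$ indices lie in heavy rows, and let $\mathsf S=1-\mathsf C$. Both commute with $\mathsf E$. Insert $1=\mathsf S+\mathsf C$ at each of the $m+1$ factors $\mathsf E$ in (7). It suffices to bound each of the resulting $2^{m+1}$ terms.

*Step 2: terms with at least $m/4$ factors $\mathsf C$.* By inclusion–exclusion over sets of rows,
$$\mathsf C=\sum_{T\subseteq T',\ |T'|\le j/k}(-1)^{|T'\setminus T|}\,1\{\text{all rows of }T'\text{ are heavy}\}\,1\{\text{at least }j/100\text{ indices lie in }T\}.$$
There are at most $C^j(N/j)^{j/k}$ summands. Split each one according to which indices lie in $T'$ and how many lie in each row of $T'$. This gives at most $4^j$ pieces. Given the set of indices, the indicator of prescribed occupation numbers $(n_l)$ is the average, over independent uniform angles $(\theta_l)$, of
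$$e^{-\mathrm i\sum_ln_l\theta_l}\prod_{i:\,\mathrm{row}(x_i)\in T'}e^{\mathrm i\theta_{\mathrm{row}(x_i)}}.$$
So $\mathsf C$ has an expansion of mass $C^j(N/j)^{j/k}$ into tensor products of tame diagonal matrices. In each product, at least $j/100$ factors are *confined*, that is, supported on at most $j$ rows of $\Omega$. The same mass bound holds for $\mathsf S=1-\mathsf C$.

Expand every factor of the term except the final $\mathsf H$, using $\rho=3$ for $\mathsf D$. We obtain a combination of products $A_1\otimes\dots\otimes A_j$ with total coefficient at most $C^j(N/j)^{(m+1)j/k}$. Each $A_i$ is a product of tame diagonal matrices, shifts $S_f$, the $W_s$, and possibly copies of $J$. Let $v_i$ count its confined factors, so that $\sum_iv_i\ge mj/400$.

Take absolute values of these factors. The normalized sum of entries then factorizes at every copy of $J$. Apply Assumption 1(c) to each segment, noting that $N^{-1/3}\le(j/N)^{m+1}$. This gives
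$$\|A_i\|_*^2\le\frac1M\sum_{x,y}|A_i(x,y)|\le2^{m+1}(j/N)^{v_i}.$$
The term therefore has cost at most $C^j(j/N)^{j\{m/800-(m+1)/k\}}\le(Cj/N)^j$.

*Step 3: the other terms.* We will show that, for $W=W_s$,
$$\|\mathsf S\mathsf E\,W^{\otimes j}\tilde\Lambda\,\mathsf E\mathsf S\|\le N^{-j/(10^5k^3)}.\tag{8}$$
In each remaining term, at least $m/2$ stages have $\mathsf S$ on both sides. Since $\mathsf S\mathsf E$ is a projection and all factors are contractions, (8) bounds the operator norm of the term by $N^{-5j}$. Expanding in matrix units then bounds its cost by $M^{2j}N^{-5j}=N^{-j}$, which completes the proof.

To prove (8), let $u,v$ be unit vectors in the range of $\mathsf D\mathsf S\mathsf E$, and fix $I$ with $|I|\ge j/4$. Put $V_i=W-J$ for $i\in I$ and $V_i=J$ otherwise. Up to a factor $2^j$, it suffices to bound
$$\sum_{x,y}\overline{u(x)}\,v(y)\prod_iV_i(x_i,y_i).\tag{9}$$
An index $i$ *clashes* if it is light in $x$ and another index $i'$ in the same row of $x$ has $y_{i'}$ of the same color as $y_i$.

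First consider pairs $(x,y)$ with at least $j/100$ clashing indices. Bound $|V_i|$ by $W+J$ and expand into $2^j$ doubly stochastic product kernels. The function $|u|^2$ is invariant under every $S_f$, so we may shift each row of $x$ by an independent uniform amount. By Assumption 1(b), under each kernel the non-heavy rows then contain clashes independently, each with probability at most $4k^2/K$. At least $j/(100k)$ rows must contain a clash. By Cauchy–Schwarz, these pairs contribute at most
$$C^jK^{-j/(200k)}.\tag{10}$$

For the other pairs, split $v$ according to the colors of the $y_i$ and the set of indices that are light in $y$. This gives at most $(2K)^j$ pieces. On each piece, the set of clashing indices depends only on the rows of $x$. At least $j/5$ indices of $I$ are light in both tuples and do not clash.

Select each color independently with probability $1/k$. For each of these indices, the probability that its color is selected, while the colors of all other indices in its row of $x$ are not, is at least $1/(3k)$. Some selection therefore achieves this for a set $I'$ of at least $j/(15k)$ of them. Let $I_1$ be the set of all indices with unselected colors. Choose $(I_1,I')$ as a function of the rows of $x$, and split $u$ accordingly into at most $4^j$ pieces.

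Next, as a function of the rows of $y$, choose $I_2\subseteq I'$ containing one index from each row of $y$ that $I'$ meets. Split $v$ accordingly into at most $2^j$ further pieces, and put $I_3=[j]\setminus(I_1\cup I_2)$. Then $|I_2|\ge j/(15k^2)$. For $i\in I_2$, all other indices in its row of $x$ belong to $I_1$. All other indices in its row of $y$ have the same color as $i$, and so belong to $I_3$.

Each resulting pair of pieces $u',v'$ was obtained by multiplying by indicators that depend only on rows. Both are therefore still invariant under every $S_f$. An invariant vector is a combination of products of the $e_{l,\xi}$ in which the frequencies in each row sum to zero. In $u'$, the frequency of an index in $I_2$ is thus determined by its row and the basis vector on $I_1$. Hence $u'=\Pi u'$ for a projection
$$\Pi=\sum_e|e\rangle\langle e|_{I_1}\otimes\Pi_{\xi_e}^{\otimes I_2}\otimes1_{I_3}.$$
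Likewise $v'=\Pi'v'$, where $\Pi'$ is controlled by $I_3$ and acts trivially on $I_1$. Writing $V_B=\bigotimes_{i\in B}V_i$, we have
$$\Pi\,V_{[j]}\,\Pi'=V_{I_3}\,(\Pi V_{I_2}\Pi')\,V_{I_1}.$$
The outer factors are contractions. The middle factor is block diagonal, with blocks $\{\Pi_\xi(W-J)\Pi_{\xi'}\}^{\otimes I_2}$. By Assumption 1(a), the pairs with fewer than $j/100$ clashes contribute to (9) at most
$$(16K)^jN^{-j/(120k^2)}\le16^jN^{-j/(240k^2)}.$$
Together with (10) and the choice of $K$, this proves (8) for large $N$. ∎

### H. Proofs of Theorems 2 and 3

*Theorem 2.* Let $Q$ be as in Lemma 4. Let $F$ apply, in order,
$$S_{f_0},\ W_1,\ S_{f_1},\ \dots,\ W_m,\ S_{f_m},\ W_{m+1},$$
where the $f_s$ are uniform, the $W_s$ are $d$-wise independent, and all factors are independent. Inversion and composition with $\sigma$ preserve $d$-wise independence. By Lemma 3, there is therefore an absolute constant $r_*$ such that $\Psi_{r_*}$ is within total variation distance $O(1/N)$ of $F^{-1}\circ Q$. It suffices to prove $\varepsilon_t(F^{-1}\circ Q)=O(N^{-1/2})$.

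Fix a pure input state $\psi_0$, including a reference system, and an observable $O$ with $\|O\|\le1$. We may assume that $\psi_0$ is supported on tuples of distinct points. Indeed, there is a permutation-equivariant isometry that stores the equality pattern of a tuple in the reference system and extends its list of distinct values to length $t$ in uniform superposition.

Apply $Q$ and purify its randomness. Then delete the components in which the input tuple is not peelable. By Lemma 4, this changes the state by $O(N^{-1/2})$. By Lemma 2 with $s=8$, the resulting vector $\psi$ is spread. Let $p$ be the function associated with $\psi$ and $O$.

By Lemma 6, at a cost $O(1/N)$ we may fix $W_1,\dots,W_m$ satisfying Assumption 1. Compare $F$ with the uniform permutation obtained by making $W_{m+1}$ uniform. Hoeffding components of degree at most $d$ have the same expectation in the two cases. For $j>d$ and any fixed $W_{m+1}$, the identity $\mathsf Hp_z=p_z$, Lemma 5 and Theorem 1 give
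$$|\mathcal P_j(\mathsf KW_{m+1}^{\otimes j})|=|\mathcal P_j(\mathsf D\mathsf K\mathsf HW_{m+1}^{\otimes j})|\le(Ct/N)^j .$$
Choose $c_*\le1/400$ so that this is at most $2^{-j}$. The two expectations of $p$ then differ by at most $2^{1-d}$. Adding the errors proves the theorem. ∎

*Theorem 3.* Set $r_0=24r_*$, $c=c_*/4$ and $h=\lfloor r/r_0\rfloor$. Write $\Psi_r=P_2P_1$, where each factor has at least $12hr_*$ rounds. The inverse of $\Psi_s$ has the law of $\sigma\Psi_s\sigma$, and hence the same parallel error as $\Psi_s$. By (1) and Theorem 2, both errors in Lemma 1 are at most $N^{-4h}$. Thus
$$\mathrm{Adv}_q(\Psi_r)\le(32q+4)N^{-2h}\le N^{-h}.$$

For the converse, query $rN$ fixed distinct inputs and accept if some choice of round functions explains the answers. The network is always accepted. A uniform permutation has at least $(M/2)^{rN}$ equally likely lists of answers, of which at most $N^{rN}$ are accepted. ∎

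## References

Alon, N. and S. Lovett (2013). Almost $k$-wise vs. $k$-wise independent permutations, and uniformity for general group actions. *Theory of Computing* 9.

Bhaumik, R. (2026). 4-round (resp. 5-round) Luby–Rackoff construction is—indeed—a qPRP (resp. qSPRP). arXiv:2612.31358.

Bhaumik, R., B. Cogliati, J. Ethan, and A. Jha (2024). Mind the bad norms. *ASIACRYPT*.

Bhaumik, R., C. Guo, X. Guo, and A. Jha (2026). Indistinguishability of sum of permutations: A Fourier analytic route to classical and quantum security. arXiv:2609.35421.

Carolan, J. (2025). Compressed permutation oracles. arXiv:2509.18586.

Choi, W., M. Hhan, and J. Jang (2026). Quantum security of XOR of permutations via Fourier analysis. arXiv:2609.34413.

Cogliati, B., A. Dutta, M. Nandi, J. Patarin, and A. Saha (2023). Proof of mirror theory for a wide range of $\xi_{\max}$. *EUROCRYPT*.

Diaconis, P. (1988). *Group Representations in Probability and Statistics*. IMS.

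Hoang, V. T. and P. Rogaway (2010). On generalized Feistel networks. *CRYPTO*.

Hoeffding, W. (1948). A class of statistics with asymptotically normal distribution. *Annals of Mathematical Statistics* 19.

Hosoyamada, A. and T. Iwata (2019). 4-round Luby–Rackoff construction is a qPRP. *ASIACRYPT*.

Ito, G., A. Hosoyamada, R. Matsumoto, Y. Sasaki, and T. Iwata (2019). Quantum chosen-ciphertext attacks against Feistel ciphers. *CT-RSA*.

Kretschmann, D., D. Schlingemann, and R. F. Werner (2008). The information-disturbance tradeoff and the continuity of Stinespring's representation. *IEEE Transactions on Information Theory* 54.

Kuwakado, H. and M. Morii (2010). Quantum distinguisher between the 3-round Feistel cipher and the random permutation. *ISIT*.

Luby, M. and C. Rackoff (1988). How to construct pseudorandom permutations from pseudorandom functions. *SIAM Journal on Computing* 17.

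Maurer, U. and K. Pietrzak (2003). The security of many-round Luby–Rackoff pseudo-random permutations. *EUROCRYPT*.

Maurer, U. and K. Pietrzak (2004). Composition of random systems: When two weak make one strong. *TCC*.

Maurey, B. (1979). Construction de suites symétriques. *C. R. Acad. Sci. Paris* 288.

Patarin, J. (2004). Security of random Feistel schemes with 5 or more rounds. *CRYPTO*.

Siegel, A. (2004). On universal classes of extremely random constant-time hash functions. *SIAM Journal on Computing* 33.

Tomamichel, M., S. Fehr, J. Kaniewski, and S. Wehner (2013). A monogamy-of-entanglement game with applications to device-independent quantum cryptography. *New Journal of Physics* 15.

Vaudenay, S. (2003). Decorrelation: A theory for block cipher security. *Journal of Cryptology* 16.

Watrous, J. (2018). *The Theory of Quantum Information*. Cambridge University Press.

Zhandry, M. (2012). How to construct quantum random functions. *FOCS*.

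Zhandry, M. (2019). How to record quantum queries, and applications to quantum indifferentiability. *CRYPTO*.
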